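# The asymptotic relative entropy of entanglement of arbitrary bipartite states

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every finite-dimensional bipartite state, we express the asymptotic relative entropy of entanglement with respect to PPT states as the common value of two dual convex programs on a single copy. This value can be approximated in time polynomial in the dimension and the inverse accuracy. The optimizer also determines the Gaussian second-order term, with remainder $O(\ln n)$, for testing $n$ copies of the state against all PPT states. We solve the programs in closed form for Werner states and for a four-parameter family of two-qubit states.

---

The quantities that govern entanglement manipulation refer to many copies of a state. For pure states this causes no difficulty, since the entropy of a subsystem is additive. Measures of mixed-state entanglement often fail to be additive, and their value on one copy then only bounds the rate of interest. A central example is the relative entropy of entanglement [1,2],

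$$E_R(\rho)=\min_{\tau\in\mathcal D}S(\rho\|\tau),\qquad S(\rho\|\tau)=\mathrm{tr}[\rho\ln\rho-\rho\ln\tau].\tag{1}$$

Here $\mathcal D$ consists of the states whose partial transpose $\tau^\Gamma$ is positive (PPT states), and logarithms are natural. The operationally relevant quantity is

$$E_R^\infty(\rho)=\lim_{n\to\infty}E_R(\rho^{\otimes n})/n.\tag{2}$$

It is an upper bound on the distillable entanglement. By the generalized quantum Stein's lemma [3], it is also the exponential decay rate of

$$\beta_n(\varepsilon)=\min\Big\{\max_{\tau\in\mathcal D}\mathrm{tr}[Q\tau]\ :\ 0\le Q\le\mathbb 1,\ \mathrm{tr}[Q\rho^{\otimes n}]\ge1-\varepsilon\Big\},\tag{3}$$

the least probability of mistaking a PPT state for $\rho^{\otimes n}$.

Audenaert, Eisert, Jané, Plenio, Virmani and De Moor evaluated the limit (2) for Werner states [4]. Their result was extended to orthogonally invariant states [5] and, recently, to two multiparameter families of high symmetry by Brinster *et al.* [6]. Criteria for additivity are known [7], but additivity can fail even for two qubits [8].

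For general states, progress has come from a hierarchy of semidefinite relaxations of $\mathcal D$ [9]. Fang, Fawzi and Fawzi approximated the corresponding regularized entropies by many-copy programs, whose size is exponential in the dimension [10]. Ao, Philip and Streltsov showed that regularizing with respect to the limit of the hierarchy gives $E_R^\infty$, and deduced that $E_R^\infty$ is additive [11]. Mele, Sen and Lami proved that the hierarchy reaches its limit at a finite level [12]. These results leave the limit over $n$ in place.

Here we remove it for all states. Let $\rho$ act on $\mathbb C^{d_A}\otimes\mathbb C^{d_B}$, and put $D=d_Ad_B$ and $k=\lfloor D/2\rfloor+1$. We write $\langle x,y\rangle=\mathrm{tr}[x^\dagger y]$ and $\|x\|^2=\langle x,x\rangle$. Powers of a positive matrix are taken on its support. A *chain* of length $l$ is a sequence of Hermitian matrices with

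$$\omega_0\ge0,\qquad-\omega_{j+1}\le\omega_j^\Gamma\le\omega_{j+1}\quad(0\le j<l).\tag{4}$$

Traces do not decrease along a chain. Let $\mathcal K$ be the set of all $\omega_0$ that begin a chain of length $k$ with $\mathrm{tr}\,\omega_k\le1$. This is the $k$-th level of the hierarchy. It is compact and convex, and it contains the PPT states. We associate with it two compact convex sets of $D\times D$ matrices,

$$\begin{aligned}\mathcal B_-&=\{x:\ xx^\dagger\le\omega\ \text{ for some }\omega\in\mathcal K\},\\ \mathcal B_+&=\{G\rho^{1/2}:\ \mathrm{tr}[G^\dagger\omega G]\le1\ \text{ for all }\omega\in\mathcal K\}.\end{aligned}\tag{5}$$

Our variables are $D\times D$ matrix functions $u(z)$. Let $\mathcal U_\pm$ be the class of those that are bounded on the strip $0\le\pm\mathrm{Re}\,z<1$, analytic on a neighbourhood of it, and satisfy

$$u(0)=\rho^{1/2},\qquad\|u(it)\|\le1,\qquad u(\pm1+it)\in\mathcal B_\pm\qquad(t\in\mathbb R).\tag{6}$$

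Values on $\mathrm{Re}\,z=\pm1$ are boundary values, and conditions on them are meant almost everywhere. Both classes are convex. The objective is the linear functional

$$e(u)=2\,\mathrm{Re}\,\langle\rho^{1/2},u'(0)\rangle .$$

**Theorem.** *Let $\rho$ be any bipartite state of finite dimension.*

*(i) The asymptotic relative entropy of entanglement with respect to PPT states is*

$$E_R^\infty(\rho)=\min_{u\in\mathcal U_-}e(u)=\max_{u\in\mathcal U_+}e(u).\tag{7}$$

*There is a function $u_*$, analytic for $|\mathrm{Re}\,z|<1$, that lies in both classes. Every such function is optimal for both programs.*

*(ii) Put $V=4\|u_*'(0)\|^2-E_R^\infty(\rho)^2$, and let $\Phi$ be the standard normal distribution function. For each fixed $\varepsilon\in(0,1)$,*

$$-\ln\beta_n(\varepsilon)=nE_R^\infty(\rho)+\sqrt{nV}\,\Phi^{-1}(\varepsilon)+O(\ln n).\tag{8}$$

*(iii) An explicit semidefinite program gives $E_R^\infty(\rho)$ to within $\delta$, in time polynomial in $D$ and $1/\delta$.*

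The programs (7) range over functions, but they involve only one copy of the Hilbert space, and (iii) is their finite version. Known single-copy bounds correspond to special trial functions. The choice $u=\omega^{-z/2}\rho^{(1+z)/2}$ with $\omega\in\mathcal K$ gives the upper bound $S(\rho\|\omega)$ of Refs. [6,11]. The choice $u=X^{z/2}\rho^{1/2}$ gives the lower bound by the measured relative entropy [10]. Asking that the first of these functions also lie in $\mathcal U_+$ yields the additivity condition of Beigi, Rubboli and Tomamichel [7]. Equation (8) extends the expansion of Li and of Tomamichel and Hayashi [13] from a single product alternative to all PPT states, however they are correlated across the copies.

**Proof:** We first show that each $u\in\mathcal U_-$ gives an upper bound and each $u\in\mathcal U_+$ a lower bound. We then construct $u_*$, and finally derive (ii) and (iii) from it. The pairing of a primal with a dual analytic function, and the use of spectral factorization, are ideas from the complex interpolation of norms [14].

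Three elementary estimates will be needed. For $x\in\mathcal B_-$ and $y=G\rho^{1/2}\in\mathcal B_+$,

$$\|x\|\le1,\qquad\|y\|\le\sqrt D,\qquad|\langle x,y\rangle|\le\|x^\dagger G\|\le1,\tag{9}$$

where the second follows from $\mathbb 1/D\in\mathcal K$.

We also use Hirschman's inequality, in a limiting form familiar from trace inequalities [15]. Let a scalar function $f$ be bounded on $0\le\mathrm{Re}\,z<1$ and analytic near this strip, with $f(0)=1$ and $|f(it)|\le1$. Then

$$\mathrm{Re}\,f'(0)\le\int\nu(t)\ln|f(1+it)|\,dt,\qquad\nu(t)=\frac{\pi}{2+2\cosh\pi t},\tag{10}$$

and $\nu$ is a probability density. To see this, bound $\ln|f(\theta)|$ by its Poisson integral, whose kernel on $\mathrm{Re}\,z=1$ is $\sin\pi\theta/(2\cosh\pi t+2\cos\pi\theta)$. Then divide by $\theta$ and let $\theta\downarrow0$.

*Upper bound:* We begin by constructing a full-rank PPT state $\tau_n$ on $n$ copies such that

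$$\omega^{\otimes n}\le M_n\tau_n\quad\text{for all }\omega\in\mathcal K,\qquad M_n=(k+2)(n+1)^{D^2-1}.\tag{11}$$

It is proved in Ref. [12] that, for a given $\omega_0$, the least value of $\mathrm{tr}\,\omega_l$ over chains of length $l$ is the same for all $l\ge k$. In an optimal chain of length $k+1$, the positive matrix $\omega_{k+1}-\omega_k^\Gamma$ therefore has trace zero. Hence each $\omega\in\mathcal K$ begins a chain with $\mathrm{tr}\,\omega_k\le1$ and $\omega_k^\Gamma\ge0$.

The relation $-B\le A\le B$ is inherited by tensor powers, as one sees by expanding them in the positive matrices $B\pm A$. Following Ref. [6], consider the sum of $k+1$ terms

$$C(\omega)=\omega_0^{\otimes n}+(\omega_1^\Gamma)^{\otimes n}+\omega_2^{\otimes n}+(\omega_3^\Gamma)^{\otimes n}+\cdots .$$

Pairing consecutive terms from the second onwards shows that $C(\omega)\ge\omega^{\otimes n}$. Pairing them from the first onwards shows that $C(\omega)^\Gamma\ge0$. In either case an unpaired last term equals $(\omega_k^\Gamma)^{\otimes n}\ge0$. Moreover, $\mathrm{tr}\,C(\omega)\le k+1$.

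To treat all $\omega$ at once, we use the determinant argument of Kiefer and Wolfowitz [16]. The purifications $v_\omega=(\omega^{1/2})^{\otimes n}$, $\omega\in\mathcal K$, span a subspace $W$ of the $n$-th symmetric power of $\mathbb C^{D^2}$. Thus $\dim W\le(n+1)^{D^2-1}$. Let $\Omega$ maximize the determinant on $W$ among convex combinations of the $|v_\omega\rangle\langle v_\omega|$. Differentiating $\ln\det$ in the direction of $|v_\omega\rangle\langle v_\omega|-\Omega$ gives $\langle v_\omega|\Omega^{-1}|v_\omega\rangle\le\dim W$, that is, $|v_\omega\rangle\langle v_\omega|\le(\dim W)\,\Omega$.

Tracing out the purifying system gives $\omega^{\otimes n}\le(\dim W)\sum_ip_i\,\omega_{(i)}^{\otimes n}$, with one fixed mixture of elements $\omega_{(i)}\in\mathcal K$. Add to $\sum_ip_iC(\omega_{(i)})$ the positive multiple of $\mathbb 1$ that raises its trace to $k+2$, and normalize. The resulting state satisfies (11).

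Now write $R=\rho^{\otimes n}$. For a full-rank state $\tau$ and a function $u$ in either class, set

$$f(z)=\mathrm{tr}\big[\tau^{z/2}\,u(z)^{\otimes n}R^{(1-z)/2}\big].\tag{12}$$

Then $f(0)=1$, the Cauchy–Schwarz inequality gives $|f(it)|\le1$, and

$$2\,\mathrm{Re}\,f'(0)=n\,e(u)-S(R\|\tau).\tag{13}$$

Take $u\in\mathcal U_-$ and $\tau=\tau_n$. On $\mathrm{Re}\,z=-1$, Eq. (11) gives $|f|\le\|\tau_n^{-1/2}u^{\otimes n}\|_\infty\|R\|_1\le\sqrt{M_n}$. Applying (10) to $f(-z)$, we obtain

$$E_R(\rho^{\otimes n})\le n\,e(u)+\ln M_n\qquad(u\in\mathcal U_-).\tag{14}$$

*Lower bound:* Here we need the multiplicativity property used in Ref. [10]. If $X\ge0$ and $\mathrm{tr}[\omega X]\le1$ for all $\omega\in\mathcal K$, then

$$\mathrm{tr}[\tau X^{\otimes n}]\le1\quad\text{for every PPT state }\tau.\tag{15}$$

Indeed, maximizing $\mathrm{tr}[\omega X]$ over $\mathcal K$ is a strictly feasible semidefinite program. Its dual supplies a chain $Y_0,\dots,Y_k$ with $Y_0\ge X$ and $Y_k\le\mathbb 1$, where $Y_{j+1}$ is the sum of the multipliers of the two inequalities in (4). Since $\tau^\Gamma$ is again a PPT state,

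$$\mathrm{tr}[\tau X^{\otimes n}]\le\mathrm{tr}[\tau Y_0^{\otimes n}]\le\mathrm{tr}[\tau^\Gamma Y_1^{\otimes n}]\le\mathrm{tr}[\tau Y_2^{\otimes n}]\le\dots\le1 .$$

Take $u\in\mathcal U_+$ and any full-rank PPT state $\tau$ in (12). On $\mathrm{Re}\,z=1$ we have $u=G\rho^{1/2}$, so $|f|\le\|\tau^{1/2}G^{\otimes n}\|\le1$ by (15). Equations (10) and (13) give $S(R\|\tau)\ge n\,e(u)$. Singular $\tau$ are covered by admixing a vanishing amount of white noise. Thus

$$E_R(\rho^{\otimes n})\ge n\,e(u)\qquad(u\in\mathcal U_+).\tag{16}$$

*Coincidence of the bounds:* Fix $0<\eta\le1$, and let $\Sigma$ be the set of measurable functions $\sigma:\mathbb R\to\mathcal K+\eta\mathbb 1$. It is a convex, weak\* compact subset of $L^\infty$.

We use the Wiener–Masani theorem [17]. It states that a measurable matrix function on the circle, bounded above and below by positive multiples of $\mathbb 1$, equals $A^\dagger A$ almost everywhere, with $A$ and $A^{-1}$ bounded and analytic in the disc. We transfer this conformally to the strip $0<\mathrm{Re}\,z<1$. For each $\sigma\in\Sigma$ we obtain a function $A_\sigma$ with

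$$A_\sigma^\dagger A_\sigma=\mathbb 1\ \text{ at }z=it,\qquad A_\sigma^\dagger A_\sigma=\sigma(t)\ \text{ at }z=1+it.$$

Its boundary values on the imaginary axis are unitary. By Morera's theorem, the reflection

$$A_\sigma(z)^{-1}=A_\sigma(-\bar z)^\dagger\tag{17}$$

therefore continues it analytically to $|\mathrm{Re}\,z|<1$. Multiplying on the left by a constant unitary, we arrange that $A_\sigma(0)=\mathbb 1$. Define

$$J(\sigma)=2\,\mathrm{Re}\,\mathrm{tr}[\rho A_\sigma'(0)],\qquad X_\sigma(t)=A_\sigma^{-1}\rho\,(A_\sigma^{-1})^\dagger\big|_{z=1+it},$$

and note that $\mathrm{tr}[\sigma(t)X_\sigma(t)]=1$.

For $\sigma,\tilde\sigma\in\Sigma$, apply (10) to $f=\mathrm{tr}[\rho A_{\tilde\sigma}A_\sigma^{-1}]$. The Cauchy–Schwarz inequality gives $|f(1+it)|^2\le\mathrm{tr}[\tilde\sigma X_\sigma]$. With $\ln y\le y-1$, this yields

$$J(\tilde\sigma)\le J(\sigma)+\int\nu\,\mathrm{tr}[(\tilde\sigma-\sigma)X_\sigma]\,dt.\tag{18}$$

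Equality holds when $\sigma=\tilde\sigma$, so $J$ is an infimum of weak\* continuous affine functions. It is therefore upper semicontinuous and attains its maximum.

Let $\sigma$ be a maximizer, and put $\sigma_s=(1-s)\sigma+s\tilde\sigma$. Using (18) with $\sigma_s$ as the base point, we find

$$0\le J(\sigma)-J(\sigma_s)\le s\int\nu\,\mathrm{tr}[(\sigma-\tilde\sigma)X_{\sigma_s}]\,dt.\tag{19}$$

To let $s\to0$, consider $B_s=A_{\sigma_s}A_\sigma^{-1}$. We have $B_s^\dagger B_s=\mathbb 1+O(s)$ uniformly on $\mathrm{Re}\,z=1$, and by (17) also on $\mathrm{Re}\,z=-1$. Let $\mathfrak m$ be the harmonic measure of these two lines as seen from the origin. Since $\int B_s\,d\mathfrak m=B_s(0)=\mathbb 1$,

$$\int\|B_s-\mathbb 1\|^2d\mathfrak m=\int\|B_s\|^2d\mathfrak m-D=O(s).$$

Along a sequence $s\to0$, the functions $X_{\sigma_s}$ thus converge to $X_\sigma$ boundedly and almost everywhere. Equation (19) then gives $\int\nu\,\mathrm{tr}[(\tilde\sigma-\sigma)X_\sigma]\,dt\le0$.

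Choose $\tilde\sigma=\omega+\eta\mathbb 1$ on an arbitrary measurable set and $\tilde\sigma=\sigma$ elsewhere, with $\omega$ running through a countable dense subset of $\mathcal K$. It follows that, for almost every $t$,

$$\mathrm{tr}[\omega X_\sigma(t)]\le1\quad\text{for all }\omega\in\mathcal K.\tag{20}$$

Now set $u_\eta(z)=A_\sigma(z)^{-1}\rho^{(1+z)/2}$. Clearly $u_\eta(0)=\rho^{1/2}$ and $\|u_\eta(it)\|=1$. At $z=1+it$ we have $u_\eta=G\rho^{1/2}$ with $GG^\dagger=X_\sigma(t)$, so $u_\eta\in\mathcal B_+$ by (20). At $z=-1+it$, Eq. (17) gives $u_\eta=A_\sigma(1+it)^\dagger\rho^{it/2}$. Hence $u_\eta u_\eta^\dagger\le\sigma(t)\in(1+D\eta)\mathcal K$, that is, $u_\eta\in\sqrt{1+D\eta}\,\mathcal B_-$.

By (9) and the maximum principle, the $u_\eta$ are uniformly bounded. Along a sequence $\eta\to0$ they converge locally uniformly to an analytic function $u_*$, and their boundary values converge weak\* to those of $u_*$. Almost-everywhere membership of a closed convex set survives weak\* limits. Thus $u_*$ lies in both classes. Together with (14) and (16), this proves (i).

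*Second order:* Write $E=E_R^\infty(\rho)$ and $w(z)=e^{-Ez/2}u_*(z)$. The kernel

$$\kappa(\zeta,z)=\langle w(-\bar\zeta),w(z)\rangle$$

is bounded and analytic for $|\mathrm{Re}\,\zeta|,|\mathrm{Re}\,z|<1$. For real $s$, the last estimate in (9) gives

$$|\kappa(z+is,z)|\le1\tag{21}$$

on both lines $\mathrm{Re}\,z=\pm1$, and hence on the whole strip. Since $\kappa(0,0)=1$, the maximum principle forces $\kappa(z,z)\equiv1$.

Expand $\kappa(z+is,z)=1+is\,a(z)-s^2b(z)+O(s^3)$. By (21) the analytic function $a$ is real, and so it is constant. Its value $a(0)=-\langle w'(0),w(0)\rangle$ has zero real part, because $e(u_*)=E$. Hence $a\equiv0$. It follows that $\langle\rho^{1/2},u_*'(0)\rangle=E/2$, that $V=4\|w'(0)\|^2$, and, again by (21), that $\mathrm{Re}\,b\ge0$.

We have shown that $\kappa-1$ is divisible by $(z-\zeta)^2$. Its mixed derivative on the diagonal gives $b(it)=\|w'(it)\|^2/2$. Near the origin, therefore,

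$$\ln\kappa(\zeta,z)=(z-\zeta)^2\big[V/8+O(|\zeta|+|z|)\big].\tag{22}$$

Suppose first that $V=0$. The non-negative harmonic function $\mathrm{Re}\,b$ then vanishes at the origin, and hence everywhere. So $w$ is constant and $u_*=e^{Ez/2}\rho^{1/2}$. Let $\Pi$ be the support projector of $\rho$. The condition on $\mathrm{Re}\,z=1$ and (15) show that the test $\Pi^{\otimes n}$ gives $\beta_n\le e^{-nE}$. The condition on $\mathrm{Re}\,z=-1$ and (11) give $R\le e^{nE}M_n\tau_n$, whence $\beta_n\ge(1-\varepsilon)e^{-nE}/M_n$. This proves (8) when $V=0$.

Now let $V>0$ and let $n$ be large. Implied constants may depend on $\rho$ and $\varepsilon$. Choose $0<t_0\le1$ so that the bracket in (22) is within $V/16$ of $V/8$ for $|\zeta|,|z|\le2t_0$, and put $\ell=t_0^{-2}\ln n$. For real $r$ define

$$\xi_\pm=\pm\frac1{2\pi i}\int_{\mathrm{Re}\,z=\pm x}w(z)^{\otimes n}\,e^{\ell z^2-rz/2}\,\frac{dz}{z},\tag{23}$$

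with both lines traversed upwards. By Cauchy's theorem these matrices do not depend on $x\in(0,1]$, and $\xi_++\xi_-=R^{1/2}$.

Put $p=\Phi(r/\sqrt{nV})$ and $\gamma_n=n^{-1/2}\ln n$. We claim that, uniformly for $p$ in a compact subinterval of $(0,1)$,

$$\langle R^{1/2},\xi_+\rangle=1-p+O(\gamma_n),\qquad\langle\xi_-,\xi_+\rangle=O(\gamma_n).\tag{24}$$

Subtracting the two then gives $\|\xi_+\|^2=1-p+O(\gamma_n)$.

To prove (24), take $x=n^{-1/2}$, $z=x+it$ and $\zeta=x+is$. Then

$$\begin{aligned}\langle R^{1/2},\xi_+\rangle&=\int\kappa(0,z)^n\,e^{\ell z^2-rz/2}\,\frac{dt}{2\pi z},\\ \langle\xi_-,\xi_+\rangle&=\iint\kappa(\zeta,z)^n\,e^{\ell(\zeta^2+z^2)+r(\zeta-z)/2}\,\frac{ds\,dt}{4\pi^2\zeta z}.\end{aligned}$$

We compare $\kappa$ with $\kappa_0=e^{V(z-\zeta)^2/8}$. Replacing $\kappa$ by $\kappa_0$ amounts to replacing $w(z)^{\otimes n}$ by the random variable $e^{zZ/2}$, where $Z$ is a centred Gaussian of variance $nV$. Then $\xi_+$ becomes $\chi=\Phi((Z-r)/\sqrt{8\ell})$ and $\xi_-$ becomes $1-\chi$. The two integrals become

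$$\mathbb E[\chi]=1-p+O(\ell/n),\qquad\mathbb E[\chi(1-\chi)]=O(\sqrt{\ell/n}).$$

It remains to bound the error made in this replacement. The factors containing $r$ are $O(1)$, and $|\kappa(\zeta,z)|\le1$ by (21). Also $|\kappa(0,z)|^2\le\kappa(-\bar z,z)=1+O(x^2)$ uniformly in $t$, by Schwarz's lemma applied to the double zero of the bounded function $\kappa-1$. So the $n$-th powers of both kernels are $O(1)$ in both integrals. By the choice of $\ell$, the regions where $|s|$ or $|t|$ exceeds $t_0$ contribute $O(n^{-1}\ln n)$.

In the remaining region we use (22). In the single integral it gives $|\kappa^n-\kappa_0^n|=O(n|z|^3e^{-nVt^2/16})$, which contributes $O(n^{-1/2})$. In the double integral it gives

$$\frac{|\kappa^n-\kappa_0^n|}{|\zeta z|}=O\Big(n(t-s)^2e^{-nV(t-s)^2/16}\big(|\zeta|^{-1}+|z|^{-1}\big)\Big).$$

Integration over $t-s$ yields $O(n^{-1/2})$, and the other integration yields $O(\ln n)$. This proves (24).

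We now take $x=1$ in (23), and write $\Lambda=nE+r$. On the right-hand line, $u_*=G\rho^{1/2}$, where $G=u_*\rho^{-1/2}$ satisfies the condition in (5). By (15) and the triangle inequality, $\xi_+=KR^{1/2}$ for a matrix $K$ with

$$\|\tau^{1/2}K\|\le e^{\ell-\Lambda/2}\quad\text{for all PPT states }\tau .$$

Let $Q$ be the spectral projector of $KK^\dagger$ for eigenvalues at least $1/n$. Then $\mathrm{tr}[Q\tau]\le ne^{2\ell-\Lambda}$ and $\|(\mathbb 1-Q)\xi_+\|\le n^{-1/2}$. Consequently

$$|\langle R^{1/2},\xi_+\rangle|\le\sqrt{\mathrm{tr}[QR]}\,\|\xi_+\|+n^{-1/2},$$

and (24) gives $\mathrm{tr}[QR]\ge1-p-O(\gamma_n)$. For $p=\varepsilon-C\gamma_n$ with a large constant $C$, the test is admissible in (3). Thus $-\ln\beta_n\ge\Lambda-O(\ln n)$.

Conversely, let $Q$ be optimal in (3). On the left-hand line, (11) gives $\|Q^{1/2}u_*^{\otimes n}\|^2\le M_n\beta_n$. Hence

$$\sqrt{1-\varepsilon}\le\|Q^{1/2}(\xi_++\xi_-)\|\le\|\xi_+\|+e^{\ell+\Lambda/2}\sqrt{M_n\beta_n}.$$

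For $p=\varepsilon+C\gamma_n$ with $C$ large, we have $\|\xi_+\|\le\sqrt{1-\varepsilon}-\gamma_n$. Thus $-\ln\beta_n\le\Lambda+O(\ln n)$. Both choices of $p$ correspond to $r=\sqrt{nV}\,\Phi^{-1}(\varepsilon)+O(\ln n)$, which proves (ii).

*Computation:* Let $N$ be the norm with unit ball $\mathcal B_-$, so that $\|x\|\le N(x)\le\sqrt D\,\|x\|$. The condition $N(x)^2\le\lambda$ is semidefinite: it asks for a chain with $xx^\dagger\le\omega_0$ and $\mathrm{tr}\,\omega_k\le\lambda$. For functions $P(z)=\sum_{|j|\le m}P_je^{2\pi jz/T}$ and numbers $\mu,\lambda\ge0$, consider the problem

$$\begin{aligned}\text{minimize}\quad&e(P)+\mu+\lambda-1\\ \text{subject to}\quad&P(0)=\rho^{1/2},\quad\mathrm{Im}\,\langle\rho^{1/2},P'(0)\rangle=0,\quad\|P_j\|\le2\min(1,e^{2\pi j/T}),\\ &\|P(it)\|^2\le1+\mu t^2,\quad N(P(-1+it))^2\le\lambda\qquad(|t|\le T/2).\end{aligned}\tag{25}$$

By periodicity the last two constraints hold for all real $t$. The function $u=P(z)\exp[\mu z^2/2+(\mu+\ln\lambda)z/2]$ then lies in $\mathcal U_-$, and $e(u)=e(P)+\mu+\ln\lambda$. So the value of (25) is at least $E$.

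We next exhibit a nearly optimal point. In this part all implied constants are universal. Let $0<\delta\le1$ and $\alpha=c\,\delta/\ln D$, with $c$ a small constant, and put

$$v(z)=u_*((1-\alpha)z)\,e^{\alpha z^2}.$$

This function satisfies the two equalities in (25), as well as $e(v)\le E$ and $\|v(it)\|\le1$. The three-lines theorem for the norm $N$ gives $N(v(-1+it))^2\le D^\alpha e^{2\alpha}$. Moreover, $\|v(x+it)\|\le4\sqrt D\,e^{-\alpha t^2}$ for $|x|\le1+\alpha$.

Expand the periodization as $\sum_{l\in\mathbb Z}v(z+ilT)=\sum_jv_je^{2\pi jz/T}$. Computing the coefficients on the lines $\mathrm{Re}\,z=\pm(1+\alpha)$ gives

$$\|v_j\|\le\frac4T\sqrt{\pi D/\alpha}\;e^{-2\pi|j|(1+\alpha)/T}.$$

Choose $T=C\alpha^{-1}\ln(D/\alpha)$, with $C$ a large constant, and $m=\lceil T^2\rceil$. On the rectangle $|\mathrm{Re}\,z|\le1$, $|\mathrm{Im}\,z|\le T/2$, the terms with $l\ne0$ and those with $|j|>m$ then have total norm at most $\vartheta=(\alpha/D)^{10}$.

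Let $P$ be the truncated series, corrected by a term $a_0+a_1\sinh(2\pi z/T)$ so that $P-v$ has a double zero at the origin. By Cauchy's estimate the matrices $a_0,a_1$ are $O(T\vartheta)$. Hence $\|P-v\|=O(T\vartheta\min(1,|z|^2))$ on the rectangle. It follows that $P$ satisfies the last line of (25) with $\mu=O(\alpha)$ and $\lambda=1+O(\alpha\ln D)$. In particular $\|P\|\le2$ on both lines, which implies the bounds on the $P_j$. For small $c$, the value of (25) is therefore at most $E+\delta/2$.

For every feasible $P$, the bounds on the $P_j$ make the first three derivatives on both lines polynomially bounded. The two equalities make $\|P(it)\|^2-1$ vanish to second order at $t=0$. So $(\|P(it)\|^2-1)/t^2$ and $N(P(-1+it))^2$ have Lipschitz constants polynomial in $D$ and $1/\delta$. Imposing the last line of (25) only on a uniform grid of polynomially many nonzero points thus lowers the value by at most $\delta/2$. The result is a semidefinite program of polynomial size.

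In the variables $P_j/\min(1,e^{2\pi j/T})$, all data of this program are polynomially bounded. After eliminating $\mu$ and $\lambda$, one minimizes a convex function with a polynomial Lipschitz constant. The domain has polynomial diameter and contains, within the affine space defined by the equalities, a unit ball around $P\equiv\rho^{1/2}$. The ellipsoid method [18] solves this problem to accuracy $\delta/2$ in polynomial time. This proves (iii). $\square$

To evaluate $E_R^\infty$ and $V$ exactly, it now suffices to exhibit one function that lies in both classes. For $X\ge0$, the condition $\|X^\Gamma\|_\infty\le1$ already ensures $\mathrm{tr}[\omega X]\le1$ on $\mathcal K$, because $\|\omega^\Gamma\|_1\le1$ there.

Consider first a Werner state on $\mathbb C^d\otimes\mathbb C^d$ with antisymmetric weight $p>1/2$. Let $F$ be the swap, and put

$$q=\min\Big(p,\frac{d+2}{2d}\Big),\qquad X=\mathbb 1-(2q-1)F .$$

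The eigenvalues of $X^\Gamma$ are $1$ and $1-(2q-1)d\ge-1$. The operator $\omega=\rho X^{-1}$ has antisymmetric weight $a=p/(2q)$ and symmetric weight $b=(1-p)/(2-2q)\le a$, with $b=0$ if $p=1$. One finds

$$\mathrm{tr}|\omega^\Gamma|=a+b+2(a-b)/d=1,\qquad|\omega^\Gamma|^\Gamma=\omega+2(a-b)F/d^2\ge0,$$

so $\omega\in\mathcal K$. Hence $u_*=X^{z/2}\rho^{1/2}$, and

$$E_R^\infty=p\ln(2q)+(1-p)\ln(2-2q),\qquad V=p(1-p)\ln^2\frac q{1-q}.\tag{26}$$

The first expression is the formula of Ref. [4]. The second shows that the fluctuations change regime at the same threshold.

The theorem also gives closed formulas when the matrices involved do not commute. In the basis $00,01,10,11$, a two-qubit state that commutes with the number of excitations has, up to a local phase, the form

$$\rho=p_1\oplus\begin{pmatrix}p_2&c\\c&p_3\end{pmatrix}\oplus p_4,\qquad c\ge0 .$$

This family contains the nonadditive examples of Ref. [8]. Suppose that $\rho$ is entangled, so that $c^2>p_1p_4$. Suppose also that $p_1+p_4>0$, since the maximally correlated case is known [2]. Put

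$$\Delta=p_2p_3-p_1p_4,\qquad y=\sqrt{(p_1+h)(p_4+h)},\qquad g=h/y,$$

where $h\in(0,\Delta]$ solves

$$(\Delta-h)(1-g^2)=p_2p_3-c^2.\tag{27}$$

The left side decreases from $\Delta$ to $0$, so there is exactly one solution. After clearing denominators, the equation is at most quadratic in $h$.

As in the inverse approach of Ref. [19], we take a state on the boundary of $\mathcal D$ together with a supporting functional:

$$\begin{aligned}\omega&=(p_1+h)\oplus\begin{pmatrix}p_2-h&y\\y&p_3-h\end{pmatrix}\oplus(p_4+h),\\ X&=\frac{p_1}{p_1+h}\oplus\begin{pmatrix}1&g\\g&1\end{pmatrix}\oplus\frac{p_4}{p_4+h}.\end{aligned}$$

The middle block of $\omega$ has non-negative diagonal and determinant $\Delta-h\ge0$, and the choice of $y$ makes $\omega$ a PPT state. The matrix $\mathbb 1-X^\Gamma$ is positive with trace at most $2$, so $\|X^\Gamma\|_\infty\le1$.

The product $\omega X$ has the same diagonal as $\rho$. Its off-diagonal entries are $c_+=y+(p_2-h)g$ and $c_-=y+(p_3-h)g$. Comparing determinants and using (27) gives $c_+c_-=c^2$. With the local filter $L=\mathrm{diag}(\sqrt{c_-},\sqrt{c_+})\otimes\mathbb 1$ and $Y=L^{-1}XL^{-1}$, we therefore have $\rho=(L\omega L)\,Y$. The two positive factors commute, because their product is Hermitian.

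Now take $u_*=L^zY^{z/2}\rho^{1/2}$. On $\mathrm{Re}\,z=1$ it has $GG^\dagger=L^{it}XL^{-it}$, and on $\mathrm{Re}\,z=-1$ it has $u_*u_*^\dagger\le L^{it}\omega L^{-it}$. Since $L^{it}$ is a local unitary, $u_*$ lies in both classes. Hence

$$E_R^\infty(\rho)=\mathrm{tr}[\rho\,(2\ln L+\ln Y)],\tag{28}$$

and $V$ is the variance of $2\ln L+\ln Y$ in the state $\rho$. Two-qubit PPT states are separable [20], so the determinant argument supplies a separable $\tau_n$ for this function. Thus (28) also holds for the measure defined with separable states.

For a single shared excitation subject to loss, one has $p_4=0$ and $c^2=p_2p_3$. Then $h=p_2p_3$, and (28) reduces to

$$E_R^\infty=p_1\ln p_1-(1-p_2)\ln(1-p_2)-(1-p_3)\ln(1-p_3).\tag{29}$$

Here the asymptotic quantity is simpler than $E_R$ itself, which has no Liouvillian expression on this family [21].

The proof of the theorem uses the many-copy states only through (11) and (15). Both properties persist if $\mathcal D$ is replaced by Rains' set $\{\tau\ge0:\|\tau^\Gamma\|_1\le1\}$ and $k$ by $1$, since that set contains all mixtures of the $\omega^{\otimes n}$. All three parts therefore hold for the regularized Rains bound as well. For separable states in general dimension we have no counterpart of (15), and the theorem makes no claim about that case.

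---

[1] V. Vedral, M.B. Plenio, M.A. Rippin and P.L. Knight, Phys. Rev. Lett. **78**, 2275 (1997).

[2] E.M. Rains, Phys. Rev. A **60**, 179 (1999); IEEE Trans. Inf. Theory **47**, 2921 (2001).

[3] F.G.S.L. Brandão and M.B. Plenio, Commun. Math. Phys. **295**, 791 (2010). Complete proofs are due to M. Hayashi and H. Yamasaki, Nat. Phys. **21**, 1988 (2025), and L. Lami, IEEE Trans. Inf. Theory **71**, 4454 (2025).

[4] K. Audenaert, J. Eisert, E. Jané, M.B. Plenio, S. Virmani and B. De Moor, Phys. Rev. Lett. **87**, 217902 (2001).

[5] K. Audenaert, B. De Moor, K.G.H. Vollbrecht and R.F. Werner, Phys. Rev. A **66**, 032310 (2002).

[6] R. Brinster, T.V. Kondra, H. Kampermann, D. Bruß and N. Wyderka, arXiv:2609.20698.

[7] R. Rubboli and M. Tomamichel, arXiv:2211.12804; S. Beigi, R. Rubboli and M. Tomamichel, arXiv:2507.05696.

[8] X. Wang and R. Duan, Phys. Rev. A **95**, 062322 (2017).

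[9] X. Wang, M. Jing and C. Zhu, Phys. Rev. Lett. **134**, 190202 (2025); L. Lami, F.A. Mele and B. Regula, Phys. Rev. Lett. **134**, 090202 (2025).

[10] K. Fang, H. Fawzi and O. Fawzi, arXiv:2411.04035 and arXiv:2502.15659.

[11] J. Ao, A. Philip and A. Streltsov, arXiv:2608.20063.

[12] F.A. Mele, S. Sen and L. Lami, arXiv:2611.41528, Theorem 1 and its proof. Their level $p$ corresponds to chains of length $p+1$.

[13] K. Li, Ann. Statist. **42**, 171 (2014); M. Tomamichel and M. Hayashi, IEEE Trans. Inf. Theory **59**, 7693 (2013).

[14] R.R. Coifman, M. Cwikel, R. Rochberg, Y. Sagher and G. Weiss, Adv. Math. **43**, 203 (1982).

[15] I.I. Hirschman, J. Anal. Math. **2**, 209 (1952); D. Sutter, M. Berta and M. Tomamichel, Commun. Math. Phys. **352**, 37 (2017).

[16] J. Kiefer and J. Wolfowitz, Can. J. Math. **12**, 363 (1960).

[17] N. Wiener and P. Masani, Acta Math. **98**, 111 (1957).

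[18] M. Grötschel, L. Lovász and A. Schrijver, *Geometric Algorithms and Combinatorial Optimization* (Springer, Berlin, 1988).

[19] A. Miranowicz and S. Ishizaka, Phys. Rev. A **78**, 032310 (2008).

[20] M. Horodecki, P. Horodecki and R. Horodecki, Phys. Lett. A **223**, 1 (1996).

[21] *No Liouvillian Formula for the Relative Entropy of Entanglement of Two Qubits*, arXiv:2612.41314.
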